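# Nagata's problem for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,L)$ be a very general primitively polarized K3 surface of degree $d$. We prove that the Seshadri constant of $L$ at $r$ very general points has the maximal value $\sqrt{d/r}$ for every $r\ge1$ when $4\mid d$, and for every $r\ge24$ in all degrees. We also prove maximality at any even number of points on very general abelian surfaces.

## 1. Introduction

We work over $\mathbb C$. Let $L$ be an ample line bundle on a smooth projective surface $X$, and let $x_1,\dots,x_r$ be very general points. The Seshadri constant is

$$\varepsilon(L;r)=\inf_C\frac{L\cdot C}{\sum_i\operatorname{mult}_{x_i}C},$$

where $C$ runs over the curves through at least one $x_i$. It satisfies $\varepsilon(L;r)\le\sqrt{L^2/r}$.

Let $(X,L)$ be a very general primitively polarized K3 surface of degree $d=L^2$. The K3 analogue of Nagata's conjecture says that

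$$\varepsilon(L;r)=\sqrt{d/r}\tag{$*$}$$

for all $d$ and $r$. It would follow from the Segre-type conjecture of De Volder and Laface [DL].

### Previous results

Equality $(*)$ was known in the following cases.

* It holds if $d/r$ is a perfect square, by Knutsen [Kn] for $r=1$ and by Szemberg's bound $\varepsilon(L;r)\ge\lfloor\sqrt{d/r}\rfloor$ in general [Sz].
* OpenAI proved Nagata's conjecture [O1], and maximality for $r\gg0$ on every polarized surface [O2]. Bruce [Br, Theorem A] obtained the threshold predicted by the Nagata–Biran–Szemberg conjecture, which for our surfaces is $r\ge d$.
* Rollenske [Ro] proved $(*)$ for $(d,r)=(2,1)$, and Cao [Ca] proved it for $d=4$ and all $r$. Another version of [Ca] concerns complete intersections, so we claim no novelty for $d\le8$.
* By the product inequality of Roé and Ross [RR] and Nagata's conjecture, $(*)$ for $r$ implies $(*)$ for $rs$ when $s=4$ or $s\ge9$.

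Zahariuc [Za] solved the interpolation problem for the primitive system $|L|$. Equality $(*)$ requires control of all the systems $|kL|$.

### New results

**Theorem A.** *Let $(X,L)$ be a very general primitively polarized K3 surface of degree $d$.*

1. *If $4\mid d$, that is, if the genus is odd, then $(*)$ holds for every $r\ge1$.*
2. *For every $d$, equality $(*)$ holds for every $r\ge24$. If $d\ge3000$, it holds for every $r\ge13$.*
3. *For all $d$ and $r$ we have $\varepsilon(L;r)\ge\sqrt{d/r}\cdot\sqrt{d/(d+2)}$.*

Part 1 settles the problem in odd genus. It gives irrational one-point Seshadri constants on K3 surfaces of Picard number one in infinitely many degrees, such as $\sqrt{12}$, $\sqrt{20}$ and $\sqrt{24}$. Part 2 replaces the threshold $r\ge d$ by an absolute constant.

We do not prove $(*)$ in full. The cases not covered all have $d\equiv2\pmod4$. They have $r\le12$, apart from finitely many pairs $(d,r)$ with $13\le r\le23$.

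**Theorem B.** *Let $(A,L)$ be a very general polarized abelian surface of type $(1,n)$. Then $\varepsilon(L;r)=\sqrt{2n/r}$ for every even $r$.*

For $r=1$ this equality fails unless $2n$ is a square [Ba].

### Method and credit

Galati and Knutsen [GK] computed Seshadri constants in degrees 6 and 8. They degenerated the K3 surface to two rational surfaces glued along an elliptic curve, and let the multiple point fall onto the double curve. They used this to construct curves with a triple point. We use the same device to prove that very singular curves do not exist. Proposition 3 shows that, at a point of the double curve, the numbers of points that the two components can carry add up. These numbers need not be integers.

To treat the components we use theta functions on a Tate curve, whose exponents can be sheared by a real parameter. This idea is from [O1], as explained by Tevelev [Te]. On an elliptic ruled surface the exponents fill a parallelogram. We divide by an involution, which cuts the parallelogram to a triangle. Quotients were used earlier by Laface and Ugaglia [LU] to obtain irrational Seshadri constants.

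## 2. Weighted orders of vanishing

A *germ* $(p,\Gamma)$ is a smooth analytic curve germ $\Gamma$ centred at a smooth point $p$ of a surface. Choose coordinates $(s,x)$ at $p$ with $\Gamma=\{s=0\}$. For real $\rho\ge1$ put

$$v_\rho\Big(\sum a_{ij}s^ix^j\Big)=\min\{\,i+j/\rho:\ a_{ij}\ne0\,\}.$$

Since $v_\rho(s)\ge v_\rho(x)$, this valuation does not depend on the choice of coordinates.

Let $V$ be a finite-dimensional space of functions, or of sections of a line bundle, defined near $p$. We call $V$ **$(\rho,M)$-bounded** at $(p,\Gamma)$ if $v_\rho(f)\le M$ for all nonzero $f\in V$. Equivalently, the finitely many Taylor coefficients with $i+j/\rho\le M$ define an injective map on $V$.

Write $V_n\to V$ if suitable bases of the $V_n$ converge uniformly near $p$ to a basis of $V$. Injectivity is an open condition, so we have the following principle.

**(O)** *If $V_n\to V$ and $V$ is $(\rho,M)$-bounded at a germ, then so is $V_n$ for large $n$. Boundedness also persists under small translations of the germ.*

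The first lemma is the usual collision of points along a curve; compare [Ca, Lemma 3.2].

**Lemma 1.** *Let $r$ and $m>M$ be positive integers. If $V$ is $(r,M)$-bounded at some germ, then there are $r$ distinct points such that no nonzero $f\in V$ has multiplicity $\ge m$ at all of them.*

*Proof.* Suppose not. Let $r$ distinct points of $\Gamma$ tend to $p$, and choose corresponding elements of $V$ of norm one. A subsequence converges to some $f=\sum s^if_i(x)\neq0$. Before the limit, the coefficient of $s^i$ vanishes to order $\ge m-i$ at each of the $r$ points. Hence $\operatorname{ord}f_i\ge r(m-i)$, and $v_r(f)\ge m>M$. This is a contradiction. ∎

For real numbers $a,b,c>0$ with $c\le a$, put

$$\sigma=\frac ba-\frac bc\le0,\qquad \Delta(a,b,c)=\operatorname{conv}\{(0,0),\,(b,0),\,(\sigma a,a)\}.$$

The next lemma is in the spirit of the toric estimates of [Du], [It] and [O1].

**Lemma 2.** *Assume that $\rho=ab/c^2\ge1$. Let $V$ be spanned by monomials $z^ju^h$ with $(j,h)$ in a real horizontal translate of $k\Delta(a,b,c)$. Then $V$ is $(\rho,kc)$-bounded at $((1,1),\{u=1\})$. If $c\le b$, it is also $(\rho,kc)$-bounded at $((1,0),\{z=1+u\})$.*

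*Proof.* For nonzero $f\in\mathbb C[z^{\pm1},u]$, take extrema over the exponents of $f$ and set

$$\delta^+(f)=\max\Big(j+\frac bch\Big),\qquad \delta^-(f)=\min(j-\sigma h),\qquad \delta=\delta^+-\delta^-.$$

These functions are additive on products, and $\delta(f)\le kb$ for nonzero $f\in V$. Let $g=u-1$ in the first case and $g=z-1-u$ in the second. In both cases $\delta(g)=b/c$.

Write $f=g^if_1$ with $g\nmid f_1$, and put $\kappa=\delta(f_1)/b$. Then $\kappa\le k-i/c$. Each exponent $(j,h)$ of $f_1$ satisfies $(b/a)h\le\delta(f_1)$, so $h\le\kappa a$. It follows that

$$j\ge\delta^-(f_1)+\sigma\kappa a.$$

Also $j\le\delta^+(f_1)$, and $j+h\le\delta^+(f_1)$ if $c\le b$.

Hence the restriction of $f_1$ to $\{g=0\}$ is a nonzero Laurent polynomial in $z$ with exponents in an interval of length $\kappa(b-\sigma a)=\kappa c\rho$. Its order at $z=1$ is at most this length. Therefore $v_\rho(f)\le i+\kappa c\le kc$. ∎

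## 3. A point on the double curve

Let $Y_1,Y_2$ be smooth projective rational surfaces, each containing an elliptic curve $D$ as an anticanonical divisor with $D^2=0$. Assume that the two normal bundles are inverse to each other. Then $X_0=Y_1\cup_DY_2$ is a *d-semistable* K3 surface of type II.

We use **Friedman's smoothing theorem** [Fr, Theorem 5.10]. The Kuranishi space of $X_0$ has a smooth 20-dimensional component $B$. The locally trivial d-semistable deformations form a smooth divisor $B_0=\{\tau=0\}$ in $B$. The fibres over $B\setminus B_0$ are K3 surfaces, and near a point of $D$ the family has the form $xy=\tau$.

Fix line bundles $L_i$ on $Y_i$ with the following properties:

* $L_1|_D\cong L_2|_D$, and this bundle has positive degree;
* $d=L_1^2+L_2^2>0$;
* some $\beta\in\operatorname{Pic}Y_1$ has $\beta\cdot D=0$ and $\beta\cdot L_1=\pm1$.

For $w\in\mathbb Q$ and a positive integer $k$ with $kw\in\mathbb Z$, put

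$$H_1=L_1-wD,\qquad H_2=L_2+wD,\qquad V_i=H^0(Y_i,kH_i).$$

**Proposition 3.** *Assume one of the following.*

**(I)** *For some ordering $\{i,j\}=\{1,2\}$, the space $V_i$ is $(\rho,M)$-bounded at a germ centred off $D$, and $H^0(Y_j,kH_j-D)=0$.*

**(II)** *There are a point $p\in D$ and germs $(p,\Gamma_i)$ in $Y_i$, transverse to $D$, such that $V_i$ is $(\rho_i,M)$-bounded at $(p,\Gamma_i)$ for $i=1,2$. In this case put $\rho=\rho_1+\rho_2$.*

*Then there is a K3 surface $X$ with a primitive effective class $L$ of square $d$ such that $H^0(X,kL)$ is $(\rho,M)$-bounded at some germ.*

*Proof.* **Step 1: smoothing with the line bundle.** Glue $L_1$ and $L_2$ to a line bundle $L_0$ on $X_0$. After shrinking $B$, the class $c_1(L_0)$ extends over the family $\pi$. The sheaf $R^2\pi_*\mathcal O$ is invertible and commutes with base change. The image of the class in this sheaf is therefore a holomorphic function $\psi$ on $B$, and $\psi(0)=0$.

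The function $\psi$ does not vanish identically on $B_0$. To see this, compose the gluing map with a small nonzero translation of $D$. This preserves d-semistability, because the normal bundles have degree zero. It destroys the isomorphism $L_1|_D\cong L_2|_D$, because these bundles have positive degree.

So the hypersurface $\{\psi=0\}$ contains a curve germ meeting $B_0$ only at $0$. Over its normalization we obtain a family $\mathcal X$ over a disc, with K3 fibres $X_t$ for $t\ne0$. By the exponential sequence, $\mathcal X$ carries a line bundle $\mathcal L$ restricting to $L_i$ on $Y_i$.

The bundle $L_t=\mathcal L|_{X_t}$ has square $d$. Since $\beta\cdot D=0$, the class $\beta$ is represented by a 2-cycle in $Y_1\setminus D$. This cycle moves to $X_t$ and has degree $\pm1$ there, so $L_t$ is primitive. The curve $D$ is nef on both components, so $H^0(X_0,-L_0)=0$. Semicontinuity and Riemann–Roch show that $L_t$ is effective.

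Over $B$, let $\mathcal Y_1$ be the component of $\pi^{-1}(B_0)$ containing $Y_1$. The bundle $\mathcal O(\mathcal Y_1)$ restricts to $\mathcal O(-D)$ on $Y_1$ and to $\mathcal O(D)$ on $Y_2$. It is trivial on the smooth fibres. Pull it back to $\mathcal X$ and put $\mathcal M=\mathcal L^k\otimes\mathcal O(kw\mathcal Y_1)$.

The direct image of $\mathcal M$ on the disc is free. Let $\phi_1,\dots,\phi_N$ be a basis. These sections restrict to a basis of $H^0(X_t,kL_t)$ for small $t\neq0$, and to linearly independent sections on $X_0$.

**Step 2: case (I).** A section on $X_0$ that vanishes on $Y_i$ lies in $H^0(Y_j,kH_j-D)=0$. So the $\phi_\nu$ remain independent on $Y_i$. The family is a product near the given germ, and (O) applies.

**Step 3: case (II).** Choose coordinates $(x,y,s)$ at $p$ such that $X_t=\{xy=\tau(t)\}$, with $Y_1=\{y=0\}$ and $Y_2=\{x=0\}$ in $X_0$. By transversality, $\Gamma_1=\{s=g_1(x)\}$ and $\Gamma_2=\{s=g_2(y)\}$. Replace $s$ by $s-g_1(x)-g_2(y)$, so that both germs are given by $s=0$. After rescaling, the chart contains $|x|,|y|,|s|\le1$, and $\mathcal M$ is trivial on it.

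Put $\alpha=\rho_2/\rho$ and $x_t=|\tau(t)|^\alpha$. On $X_t$ use the coordinates $(s,x)$, and consider the germ of $\{s=0\}$ at $x=x_t$. We claim that $H^0(X_t,kL_t)$ is $(\rho,M)$-bounded there for small $t\neq0$.

Suppose not. Let $M'$ be the least number of the form $i+j/\rho$, with integers $i,j\ge0$, that exceeds $M$. Along a sequence $t\to0$ there are sections $f_t$ with $v_\rho(f_t)\ge M'$. Normalize their coefficient vectors in the basis $\phi_\nu$ and pass to a subsequence. Then the $f_t$ converge to a nonzero section $f_0$ on $X_0$, and they are bounded on the chart by a constant $C$.

Write $f_t=\sum_is^if_{t,i}(x)$. By Cauchy's estimate, $|f_{t,i}|\le C$ on the annulus $|\tau|\le|x|\le1$. Fix $i<M'$ and put $\mu=\rho(M'-i)$. The function $f_{t,i}$ vanishes to order $\ge\mu$ at $x_t$. Hence

$$\log|f_{t,i}(x)|-\mu\log|x-x_t|+\alpha\mu\log|x|$$

is subharmonic on the annulus, or identically $-\infty$.

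On the outer circle we have $|x-x_t|\ge1-x_t$. On the inner circle we have $|x-x_t|\ge|\tau|^\alpha(1-|\tau|^{1-\alpha})$. So the function is at most $\log C+o(1)$ on the boundary. The maximum principle gives

$$|f_{t,i}(x)|\le(C+o(1))\,|x-x_t|^\mu\,|x|^{-\alpha\mu}.$$

Let $t\to0$, first with $x$ fixed and then with $y=\tau/x$ fixed. We obtain

$$|f_{0,i}|\le C|x|^{\rho_1(M'-i)}\ \text{ on }Y_1,\qquad |f_{0,i}|\le C|y|^{\rho_2(M'-i)}\ \text{ on }Y_2.$$

Thus $v_{\rho_1}(f_0|_{Y_1})\ge M'$ and $v_{\rho_2}(f_0|_{Y_2})\ge M'$. Since $M'>M$, both restrictions are zero. This contradicts $f_0\ne0$. ∎

## 4. Theta functions

For $0<q<1$ let $E_q=\mathbb C^*/q^{\mathbb Z}$. For an integer $n\ge1$ and $y\in\mathbb R$, let $\Theta_q(n,y)$ be the space of holomorphic functions on $\mathbb C^*$ satisfying

$$f(qz)=q^{\,y-n/2}z^{-n}f(z).$$

This is the space of sections of a line bundle of degree $n$ on $E_q$. The pair $(n,y)$ is additive under tensor product, and we put $\Theta_q(0,0)=\mathbb C$. Comparing Laurent coefficients shows that $\Theta_q(n,y)$ consists of the series

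$$\sum_{j\in\mathbb Z}\gamma_j\,q^{(j-y)^2/(2n)}z^j,\qquad\gamma_{j+n}=\gamma_j.$$

Take the basis indexed by the residue classes modulo $n$, and divide each element by its largest coefficient. As $q\to0$, this basis converges locally uniformly on $\mathbb C^*$ to independent Laurent polynomials supported in $|j-y|\le n/2$.

The next lemma is essentially due to [O1] and [Te]; see also [Ro, §4]. We include a proof because we need germs centred on the elliptic curve.

**Lemma 4.** *Let $e,n$ be positive integers and let $0<c\le1$. For all sufficiently small $q$ the following holds. If a smooth projective surface $Z$ contains a curve $E\cong E_q$ with $E^2=e$, then $H^0(Z,nE)$ is $(e/c^2,nc)$-bounded*

* *at a germ centred off $E$, and*
* *at germs transverse to $E$ centred at uncountably many points of $E$.*

*Proof.* Put $\sigma=e-e/c$ and $y=e/2-\sigma$, and let

$$U_q=\bigoplus_{h=0}^nu^h\,\Theta_q\big(e(n-h),\,y(n-h)\big).$$

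As $q\to0$, this space converges to a space of Laurent polynomials supported in the region

$$0\le h\le n,\qquad|j-y(n-h)|\le e(n-h)/2.$$

The region is a horizontal translate of $n\Delta(1,e,c)$. By (O), for small $q$ the space $U_q$ is $(e/c^2,nc)$-bounded at both germs of Lemma 2.

Translations act transitively on $\operatorname{Pic}^e(E)$. So we may identify $E$ with $E_q$ in such a way that $\mathcal O_E(E)$ is the bundle defining $\Theta_q(e,y)$. Near $z=1$, extend the coordinate $z$ and the frame of this bundle to $Z$. Let $u$ be the equation of $E$ in this frame.

Choose a basis of $H^0(Z,nE)$ adapted to the order of vanishing along $E$. Its elements have the form $u^h(\theta(z)+O(u))$, and their leading terms $u^h\theta$ are independent elements of $U_q$. Substitute $\eta u$ for $u$, divide by $\eta^h$, and let $\eta\to0$. The resulting spaces converge to a subspace of $U_q$.

By (O), for small $\eta$ we get a germ of each kind. Translating the transverse germ in the $z$-direction gives uncountably many centres. ∎

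The following surface will be the component $Y_2$ in all our degenerations.

**Proposition 5.** *Let $b$ be a positive even integer, $a$ a positive rational number, and $0<c\le a$. Assume that $\rho=ab/c^2\ge1$. Let $k$ be a positive integer with $ka/2\in\mathbb Z$.*

*For all sufficiently small $q$ there is a smooth rational surface $Y$ with an anticanonical curve $D\cong E_q$ and a ruling with fibre class $F$, such that $D^2=0$, $F\cdot D=2$, and*

$$H^0\Big(Y,\ k\Big(\frac b2F+\frac a2D\Big)\Big)$$

*is $(\rho,kc)$-bounded at a germ centred off $D$. If $c\le b$, then for all but countably many $p\in D$ this space is also $(\rho,kc)$-bounded at a germ centred at $p$ and transverse to $D$.*

*Proof.* **The surface.** Let $\sigma=b/a-b/c$, and consider the ruled surface

$$R=(\mathbb C^*\times\mathbb P^1)\big/\big\langle(z,u)\mapsto(qz,q^{-\sigma}u)\big\rangle\longrightarrow E_q.$$

The involution $\iota(z,u)=(z^{-1},u^{-1})$ descends to $R$. It exchanges the disjoint sections $D_0=\{u=0\}$ and $D_\infty=\{u=\infty\}$, which have square zero. It has eight fixed points, all off these sections.

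Let $Y$ be the minimal resolution of the eight nodes of $R/\iota$, and let $D$ be the image of $D_0$. Then $D\cong E_q$ and $D^2=0$. The invariant form $\frac{dz}z\wedge\frac{du}u$ shows that $K_Y=-D$. The surface $Y$ is ruled over $E_q/\pm1\cong\mathbb P^1$, so it is rational, and $F\cdot D=2$.

**The sections.** Put $n=kb/2$ and $l=ka/2$. The function $\theta=\sum_m q^{m^2}z^{2m}$ lies in $\Theta_q(2,0)$ and satisfies $\theta(z^{-1})=\theta(z)$. Its zeros $\pm\sqrt{-q}$ form a fibre of $E_q\to\mathbb P^1$. Take $F$ to be the corresponding fibre of $Y$.

A section of $nF+lD$ pulls back to an $\iota$-invariant meromorphic function on $R$ with poles bounded by $n\operatorname{div}\theta+l(D_0+D_\infty)$. Multiplying by $\theta^n$ gives an element of

$$W_q=\Big\{f=\sum_{|h|\le l}f_h(z)u^h:\ \ f_h\in\Theta_q(2n,\sigma h),\ \ f(z^{-1},u^{-1})=f(z,u)\Big\}.$$

Away from the preimages of the fixed points, $\mathbb C^*\times\mathbb C$ maps to $Y$ by a local isomorphism. There $u^lf$ is the expression of the section in a local frame. So it suffices to bound $u^lW_q$.

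**The limit.** The space $W_q$ has a basis consisting of the sums

$$\sum q^{(j-\sigma h)^2/(4n)}z^ju^h,$$

each taken over one orbit of the group generated by $(j,h)\mapsto(j+2n,h)$ and $(j,h)\mapsto(-j,-h)$. Divide each sum by its largest coefficient and let $q\to0$. The limits have disjoint supports. So $W_q$ converges to a subspace of the span $W$ of the polynomials $z^ju^h+z^{-j}u^{-h}$ with $(j,h)$ in the parallelogram

$$|h|\le l,\qquad|j-\sigma h|\le n.$$

A diagonal cuts this parallelogram into triangles $T$ and $-T$, where

$$T=\operatorname{conv}\{(-\sigma l-n,-l),\ (-\sigma l+n,-l),\ (\sigma l-n,l)\}.$$

Choose a nonzero real linear form $\alpha_1j+\alpha_2h$ that vanishes on this diagonal and is nonnegative on $T$. Substitute $(\lambda^{\alpha_1}z,\lambda^{\alpha_2}u)$ for $(z,u)$ and let $\lambda\to+\infty$. After normalization, each spanning polynomial of $W$ converges to the sum of its terms with exponent in $T$.

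The triangle $T+(0,l)$ is a horizontal translate of $k\Delta(a,b,c)$. Apply Lemma 2 and (O), and fix a large $\lambda$. We find that $u^lW$ is $(\rho,kc)$-bounded at a germ in $(\mathbb C^*)^2$. If $c\le b$, it is also bounded at a germ of the form $((z_0,0),\{z=z_0+\kappa u\})$. By (O) again, the same holds for $u^lW_q$ when $q$ is small.

The first germ can be translated off the fixed points. For the second, the matrix of Taylor coefficients depends holomorphically on $z_0\in\mathbb C^*$. It is injective for one $z_0$, hence for all $z_0$ outside a discrete set. ∎

## 5. The other component

Let $D$ be an elliptic curve with origin $o$, and let $N\in\operatorname{Pic}^0(D)$. Embed $D$ in $\mathbb P^2$ by $|3o|$. Choose points $p_1,\dots,p_9\in D$ that are very general subject to

$$\mathcal O_D\Big(9o-\sum p_i\Big)\cong N.$$

Let $Y_1$ be the blow-up of these points, with line class $\ell$ and exceptional curves $e_1,\dots,e_9$. The strict transform of $D$, again called $D$, is anticanonical and has normal bundle $N$.

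A class $n\ell-\sum m_ie_i$ orthogonal to $D$ restricts trivially to $D$ exactly when $\sum m_ip_i=0$ in the group law. Only $\sum p_i$ is prescribed, so this forces all the $m_i$ to be equal. The class is then a multiple of $D$. In particular, no class of square $-2$ restricts trivially to $D$.

**Proposition 6.** *Let $H$ be a $\mathbb Q$-divisor on $Y_1$ with $H\cdot D=b>0$ and $H^2=b^2$. Let $0<c\le b/3$, and let $k$ be sufficiently divisible. For all but countably many $p\in D$, the space $H^0(Y_1,kH)$ is $(b^2/c^2,kc)$-bounded at a germ centred at $p$ and transverse to $D$.*

*Proof.* We first show that nonzero sections of $kH$ have multiplicity at most $kb$ at $p$. The argument is standard for anticanonical surfaces; compare [Ha].

Blow up $p$, with exceptional curve $e$. Then $D'=D-e$ is anticanonical and $D'^2=-1$. The class $\xi=H-be$ satisfies

$$\xi^2=0,\qquad\xi\cdot D'=0,\qquad\xi\cdot H>0.$$

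The class $H$ lies in the positive cone, since $H^2>0$ and $H\cdot D>0$ with $D$ nef. So $\xi$ lies in the closure of the positive cone. By the Hodge index theorem, $\xi$ is nonnegative on every effective class of nonnegative square.

Let $C\ne D'$ be an irreducible curve with $C^2<0$. By adjunction, $(C^2,C\cdot D')$ is $(-1,1)$ or $(-2,0)$.

In the first case $(C+D')^2=0$, so $\xi\cdot C=\xi\cdot(C+D')\ge0$.

In the second case $C$ is disjoint from $D'$. Write its class as $C_0-me$ with $C_0\in\operatorname{Pic}Y_1$. Then $C_0|_D\cong\mathcal O_D(mp)$. The choice of $Y_1$ excludes $m=0$. With $m\neq0$ this can happen for only countably many $p$, which we discard.

Thus $\xi$ is nef. If a section of $kH$ has multiplicity $m$ at $p$, then $0\le\xi\cdot(kH-me)=b(kb-m)$. Hence $m\le kb$.

Now choose coordinates $(x,y)$ at $p$ with $D=\{y=0\}$. Choose a basis of $H^0(Y_1,kH)$ whose lowest-order homogeneous terms are independent. Substitute $(\eta x,\eta y)$ for $(x,y)$ and let $\eta\to0$. The space converges to a subspace of the space $P$ of polynomials of degree at most $kb$.

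We have $P=H^0(\mathbb P^2,\frac{kb}3E)$ for any plane cubic $E$. Apply Lemma 4 to an auxiliary cubic $E$, with self-intersection $9$, with $n=kb/3$, and with $3c/b$ in place of $c$. It shows that $P$ is $(b^2/c^2,kc)$-bounded at some germ. By a projective transformation we may take this germ to be centred at the origin and transverse to $\{y=0\}$. Scaling preserves these two properties, so (O) finishes the proof. ∎

## 6. Proof of Theorem A

**Lemma 7.** *Fix $d$, $r$ and $c>0$. Suppose that for every sufficiently divisible $k$ there is a K3 surface with a primitive effective class $L$ of square $d$ such that $H^0(kL)$ is $(r,kc)$-bounded at some germ. Then a very general primitively polarized K3 surface of degree $d$ has $\varepsilon(L;r)\ge d/(rc)$.*

*Proof.* Fix positive integers $k,m$ with $m>kc$. Consider the following condition on $(X,L,x_1,\dots,x_r)$:

> no member of $|kL|$ has multiplicity $\ge m$ at every $x_i$.

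Apply Lemma 1 to a sufficiently divisible multiple of $(k,m)$. Since we can take multiples of divisors, the condition holds in one example.

By semicontinuity it persists under small deformations. So it holds in an example with $\operatorname{Pic}X=\mathbb ZL$ and $L$ ample. The condition is Zariski open, and the moduli space of primitively polarized K3 surfaces of degree $d$ is irreducible [Hu]. Hence, for very general $(X,L)$ and very general points, it holds for all such pairs $(k,m)$ at once.

Let $C\in|kL|$ have multiplicities $m_1,\dots,m_r$ at these points. The existence of a member of $|kL|$ with at least these multiplicities is a closed condition on the $r$-tuple of distinct points. It holds at a very general tuple, hence at every tuple.

Adding the divisors obtained from the $r$ cyclic permutations of the points gives a member of $|rkL|$ with multiplicity at least $\sum m_i$ at every point. So $\sum m_i\le rkc$. As $L\cdot C=kd$ and $\operatorname{Pic}X=\mathbb ZL$, the lemma follows. ∎

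We verify the hypothesis of Lemma 7 in three cases, using one construction. In each case we specify $a,b,c$ and a class $L_1$ with $L_1\cdot D=b$ and $L_1^2=d$.

Fix a sufficiently divisible $k$, and then a sufficiently small $q$. Let $(Y_2,D)$ be the surface of Proposition 5, and put

$$L_2=\frac b2F,\qquad w=\frac a2,\qquad\text{so that}\qquad H_2=\frac b2F+\frac a2D.$$

Let $Y_1$ be the surface of §5 with $N=N_{D/Y_2}^{-1}$. Compose the identification of the two copies of $D$ with a translation so that $L_1|_D\cong L_2|_D$. This is possible because both bundles have degree $b>0$. It does not affect the normal bundles, which have degree zero.

### Case 1: all points on $Y_2$

Let $d^+$ be the element of $\{d,d+2\}$ divisible by $4$. Put

$$b=2,\qquad a=d^+/2,\qquad c=\sqrt{d^+/r}.$$

Then $ab/c^2=r$, and $c\le a$ because $d^+\ge4$. Let

$$H_1=\begin{cases}\ell-e_1&\text{if }d^+=d,\\ e_1+e_2&\text{if }d^+=d+2,\end{cases}\qquad L_1=H_1+\frac{d^+}4D.$$

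Then $L_1\cdot D=2$ and $L_1^2=d$. We may take $\beta=e_1-e_3$.

The class $kH_1-D$ is not effective, since it has negative degree on the nef class $\ell-e_1$ or $\ell$ respectively. Propositions 5 and 3(I) and Lemma 7 give

$$\varepsilon(L;r)\ge\frac d{\sqrt{rd^+}}.$$

This proves parts 1 and 3.

### Case 2: the points are shared between the components

Put $c=\sqrt{d/r}$, and suppose that there is an even integer $b$ with

$$3c\le b,\qquad b(b+c)\le d.\tag{6.1}$$

Put $a=(d-b^2)/b$. Then $a\ge c$.

The orthogonal complement of $\langle e_9,D\rangle$ in $\operatorname{Pic}Y_1$ is the negative definite lattice $E_8$. Choose an integer $n$ such that the even number $\nu=2bn-b^2-d$ is positive. Write $\nu-1=x_1^2+x_2^2+x_3^2+x_4^2$ with integers $x_i$. In the standard coordinates of $E_8$, put

$$\alpha=(1,x_1,x_2,x_3,x_4,0,0,0),\qquad\beta=(1,0,0,0,0,0,0,1).$$

Both vectors have even coordinate sum, so they lie in $E_8$. The class $L_1=be_9+nD+\alpha$ satisfies

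$$L_1\cdot D=b,\qquad L_1^2=-b^2+2bn-\nu=d,\qquad L_1\cdot\beta=-1.$$

The class $H_1=L_1-\frac a2D$ has $H_1\cdot D=b$ and $H_1^2=d-ab=b^2$. By Propositions 5 and 6, hypothesis (II) of Proposition 3 holds at a very general $p\in D$, with

$$M=kc,\qquad\rho_1=b^2/c^2,\qquad\rho_2=ab/c^2.$$

Since $\rho_1+\rho_2=d/c^2=r$, Lemma 7 gives $(*)$.

### Case 3: $d\equiv2\pmod4$ and $r\ge d$

This range is covered by [Br], but it also follows from our construction. Put

$$b=2,\qquad a=\frac{d-2}2,\qquad c=\sqrt{d/r}\le1,$$

$$H_1=D+e_1+e_2,\qquad L_1=H_1+\frac{d-2}4D,\qquad\beta=e_1-e_3.$$

Contract $e_1$ and $e_2$. The image of $D$ has self-intersection $2$, and its pullback is $H_1$. So Lemma 4 applies to $V_1$, with $\rho_1=2/c^2$ and $M=kc$.

If $d\ge6$, Proposition 5 applies to $V_2$ with $\rho_2=(d-2)/c^2$. It excludes only countably many points of $D$, while Lemma 4 supplies uncountably many. So (II) holds with $\rho=r$.

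If $d=2$, then $a=0$. Take for $Y_2$ the surface constructed in the proof of Proposition 5, with any value of $\sigma$. Then $H_2=F$, and $kF-D$ is not effective. So (I) holds with $i=1$ and $\rho=r$.

In both cases Lemma 7 gives $(*)$.

### Proof of part 2

By Cases 1 and 3 we may assume that $d\equiv2\pmod4$ and $d>r$. It remains to find an even $b$ satisfying (6.1), where $c=\sqrt{d/r}$.

Suppose that $r\ge24$.

* If $c\le4/3$, take $b=4$. Then $b(b+c)\le64/3<d$.
* If $4/3<c\le3/2$, take $b=6$. Here $d=rc^2>42$, so $d\ge46$, while $b(b+c)\le45$.
* If $c>3/2$, take the least even $b\ge3c$. Then $b(b+c)<(3c+2)(4c+2)<24c^2\le d$.

Now suppose that $r\ge13$ and $d\ge3000$. Again take the least even $b\ge3c$. The number $c_0=\sqrt{d/13}$ satisfies $c\le c_0$ and $c_0>15$. Therefore

$$b(b+c)<12c_0^2+14c_0+4<13c_0^2=d.$$

This completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Let $r$ be even, put $c=\sqrt{2n/r}$, and fix positive integers $k,m$ with $m>kc$. Consider the condition that no effective divisor numerically equivalent to $kL$ has multiplicity $\ge m$ at $r$ given points.

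This condition is open in the surface and the points, by properness of the relative Hilbert scheme. The moduli space is irreducible, and its very general member has Néron–Severi group $\mathbb ZL$. As in Lemma 7, it therefore suffices to find one example satisfying the condition.

Apply the proof of Proposition 5 with $(a,b,c)$ replaced by $(2n,2,2c)$. This is allowed because $c\le n$, and it gives $\rho=r/2$. We obtain $\sigma$ and $q$ such that $W_q$ is $(r/2,2kc)$-bounded at a germ in $(\mathbb C^*)^2$.

For $0<Q<1$, let $A$ be the quotient of $(\mathbb C^*)^2$ by the periods

$$(q,\ q^{-\sigma})\qquad\text{and}\qquad(q^{-\sigma n},\ q^{\sigma^2n}Q^n).$$

It carries a symmetric polarization $L$ of type $(1,n)$. The even sections of $2kL$ are the classical theta series

$$\sum_{j,h}\gamma_{j,h}\,q^{(j-\sigma h)^2/(4k)}\,Q^{h^2/(4k)}\,z^ju^h,\qquad\gamma_{j+2k,h}=\gamma_{j,h+2kn}=\gamma_{-j,-h}=\gamma_{j,h}.$$

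Take the basis of sums over orbits of indices, normalize it, and let $Q\to0$. Only terms with $|h|\le kn$ survive, so this space converges to a subspace of $W_q$.

By (O) and Lemma 1, for small $Q$ there are points $y_1,\dots,y_{r/2}\in A$ such that no nonzero even section of $2kL$ has multiplicity $\ge2m$ at all of them. This is an open condition, so we may assume that the $r$ points $\pm y_i$ are distinct.

Suppose that an effective divisor $C\equiv kL$ has multiplicity $\ge m$ at all the points $\pm y_i$. Let $f$ be a theta function for $C$ on $\mathbb C^2$. Its factor of automorphy is that of $kL$ times a character. Then $f(v)f(-v)$ is a nonzero even section of $2kL$ with multiplicity $\ge2m$ at each $y_i$. This is a contradiction. ∎
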